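\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\erf}{erf}

\title{Finite time breakdown of the Prandtl layer \\ on an impulsively started cylinder, \\ and under generic steady outer flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1980, van Dommelen and Shen found numerically that the boundary layer on an impulsively started circular cylinder becomes singular in finite time. We prove that this layer cannot remain smooth for all time. The same holds for every smooth obstacle, and for every monotonic initial profile with mild decay. Stagnation points are not needed: breakdown occurs whenever the steady outer flow is a Morse function on the circle, however weak its pressure gradient. No largeness or symmetry is assumed. The proof shows that a smooth layer would collect fluid in the region of rising pressure faster than viscosity can bring it to rest.
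\end{abstract}

\section{Introduction}

This paper deals with the lifespan of solutions to the Prandtl system
\begin{equation}\label{P}
\left\{
\begin{aligned}
&\pa_t u+u\pa_x u+v\pa_y u-\pa_y^2u=UU',\qquad \pa_xu+\pa_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U(x).
\end{aligned}
\right.
\end{equation}
Here $x\in\T$ is the arclength along a closed wall, $y>0$ is the rescaled distance to the wall, and $U\in C^\infty(\T)$ is the slip velocity of a steady Euler flow. The pressure is $-U^2/2$. Its gradient is \emph{favorable} where $U'\ge0$ and \emph{adverse} where $U'<0$.

The local theory of \eqref{P} is by now well understood. Data that are monotonic in $y$ can be handled in Sobolev spaces \cite{OS,AWXY,MW}, and general data in analytic spaces \cite{SC,CLS}. G\'erard-Varet and Masmoudi \cite{GM} were the first to dispense with both assumptions. They obtained well-posedness in the Gevrey class $7/4$, for profiles with a single curve of non-degenerate critical points. The exponent was raised to $2$ in \cite{LY,DG}, which matches the growth rate of the instability of \cite{GD}; see also \cite{DK}.

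The question of global existence, raised for small data at the end of \cite{GM}, has received positive answers when the pressure does not persistently oppose the flow. We refer to \cite{XZ,JLY} for monotonic flows with favorable pressure, and to \cite{PZ,WWZ} for small data with a vanishing or decaying outer flow. But a non-constant pressure on a closed wall is adverse somewhere, and Prandtl introduced his model precisely to explain the \emph{separation} that results.

The basic example, studied already by Blasius \cite{Bl}, is a circular cylinder set impulsively into uniform motion:
\begin{equation}\label{VDS}
U(x)=\sin x,\qquad u|_{t=0}=\sin x\quad\text{for } y>0 .
\end{equation}
Van Dommelen and Shen \cite{VS} computed this solution in Lagrangian variables and found a singularity at $t\approx3$, $x\approx1.94$. Their finding has been confirmed by many computations, see for instance \cite{GSS}, and is the accepted description of unsteady separation. To our knowledge it has not been proved that the solution of \eqref{P}--\eqref{VDS} has a finite lifespan. The closest results are the following.
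\begin{itemize}
\item E and Engquist \cite{EE} proved blow-up for $U=0$ and a class of large data, odd in $x$. Kukavica, Vicol and Wang \cite{KVW} did so for $U=\sin x$, again for large odd data, different from \eqref{VDS}. Both papers use the closed equation satisfied by $\pa_xu$ on an axis of symmetry, whose blow-up is described in \cite{CGIM}. This mechanism is absent from \eqref{VDS}. Indeed, in that case $|u|\le|\sin x|$, so that $|\pa_xu|\le1$ on the axes at all times.
\item For the inviscid Prandtl system, which can be solved along characteristics \cite{HH}, Collot, Ghoul and Masmoudi \cite{CGM} justified the singularity of van Dommelen and Shen.
\item Wang and Zhu \cite{WZ} gave conditions under which an adverse pressure gradient creates back flow. Back flow is not in itself a singularity: in the computations for \eqref{VDS} it appears long before $t=3$.
\item For the steady Prandtl system, separation was established in \cite{DM,SWZ}.
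\end{itemize}

\emph{We prove here that the solution of \eqref{P}--\eqref{VDS} breaks down in finite time, and that for monotonic data such a breakdown is the generic outcome under a steady outer flow.}

\section{Statements of the results}

Let $\om=\pa_yu$ be the vorticity. We call a solution of \eqref{P} \emph{regular} on $(0,T]$ if
\begin{itemize}
\item $u$ and $\om$ are $C^1$ in $(t,x,y)$ and $C^2$ in $y$ on $(0,T]\times\T\times[0,\infty)$;
\item $K:=1+\sup|\pa_xu|$ is finite;
\item $u-U$ and $\om$ tend to $0$ as $y\to+\infty$, uniformly in $x$ and locally uniformly in $t\in(0,T]$.
\end{itemize}
A regular solution is \emph{global} if it is regular on $(0,T]$ for every $T$. The constant $K$ may then grow arbitrarily fast with $T$.

We make two assumptions on the initial state. They are phrased as limits, in order to include the discontinuous datum \eqref{VDS}.

\medskip\noindent
(H1) \emph{There is a function $m(t,x,y)\in[0,1]$, nondecreasing in $y$, such that $\|u(t)-Um(t)\|_{L^\infty}\to0$ as $t\to0$.}

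\medskip\noindent
(H2) \emph{For some $\theta\in(\frac12,1)$, one has $\displaystyle Y_0:=\liminf_{t\to0}\iint_{\T\times\R_+}|U-u(t)|^\theta\,dx\,dy<\infty$.}

\medskip\noindent
For a continuous datum attained uniformly, (H1) says that each profile goes monotonically from $0$ to $U(x)$. Assumption (H2) allows any decay of order $y^{-\sigma}$ with $\sigma>1$.

We say that $x_+$ is a \emph{rear stagnation point} if $U(x_+)=0$ and $U'<0$ on an open interval with endpoint $x_+$. The zero may be degenerate.

\begin{theorem}\label{th1}
Assume that $U$ has a rear stagnation point. There is a finite time $T_*=T_*(U,\theta,Y_0)$ such that any solution of \eqref{P} which is regular on $(0,T]$ and satisfies {\rm(H1)--(H2)} has $T\le T_*$.
\end{theorem}

An \emph{impulsively started} solution is a bounded regular solution such that $u(t)\to U$ as $t\to0$, uniformly on $\{y\ge\delta\}$ for each $\delta>0$. For local existence with such incompatible analytic data, see \cite{CLS}. We check in the appendix that these solutions satisfy (H1)--(H2), with $Y_0=0$. Moreover, by conformal mapping, the potential flow without circulation past a smooth simply connected obstacle has two simple zeros on the wall, and one of them is a rear stagnation point. Hence:

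\begin{corollary}[The van Dommelen--Shen problem]\label{cor}
There is $T_*<\infty$ such that \eqref{P}--\eqref{VDS} has no bounded regular solution beyond time $T_*$. The same holds for the impulsive start of any smooth simply connected obstacle, with $T_*$ depending only on $U$.
\end{corollary}

Our second theorem does not require a stagnation point.

\begin{theorem}\label{th2}
Assume that $U'$ has finitely many zeros and changes sign at each of them. Then \eqref{P} has no global regular solution satisfying {\rm(H1)--(H2)}.
\end{theorem}

This covers all Morse functions, which form an open dense subset of $C^\infty(\T)$. Smallness does not help. For $U=1$, the impulsive start gives the global solution $\erf(y/2\sqrt t)$. For $U=1+\eps\sin x$, or for $U=\eps\sin x$, it breaks down for every $\eps\ne0$.

The theorems exclude continuation in a class of low regularity, so the breakdown is more than a loss of analytic or Gevrey regularity. They do not describe the singularity; we return to this in Section \ref{conc}.

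\medskip
Let us explain the proof. Without viscosity, a fluid particle obeys $\ddot x=UU'(x)$, as in \cite{VS,HH}, and keeps its \emph{Bernoulli defect}
$$ b:=\tfrac12(U^2-u^2). $$
For $U=\sin x$ this is a pendulum. Every particle with $b>0$ that passes the pressure minimum $x=\pi/2$ turns around before $x=\pi$, and then comes back. We set this against three properties of regular solutions, none of which depends on the size of $K$.
\begin{itemize}
\item \emph{No return.} The velocity stays nonnegative above a pressure minimum. The returning particles must therefore be stopped by viscosity.
\item \emph{Bounded dissipation.} Each profile $u(t,x,\cdot)$ first decreases and then increases. Thus a weak form of the structure assumed in \cite{GM} holds for as long as the solution is regular. Together with a pointwise bound on $\om$, this bounds $\iint\om^2$ uniformly in time.
\item \emph{Unbounded supply.} The same pointwise bound forces the layer to have at least a Gaussian tail. The incoming flux of particles with $b\ge\eps$ then tends to infinity as $\eps\to0$.
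\end{itemize}
These three properties are incompatible over long times, which gives Theorem \ref{th1}. Without a stagnation point, the particles with small $b$ escape and the last property is of no use. We show instead that $\iint b$ must grow linearly, while no region can store it at that rate. The main tool is a functional that is convex and decreasing in $\om$.

\section{A priori estimates}

In this section $u$ is regular on $(0,T]$ and satisfies (H1)--(H2). Constants depend only on $U,\theta,Y_0$. \emph{They never depend on $K$ or $T$.}

\subsection{Preliminaries}

We set
$$ g:=UU',\qquad \cP:=\pa_t+u\pa_x+v\pa_y-\pa_y^2,\qquad L:=s\pa_x+g(x)\pa_s . $$
The vector field $L$ generates the inviscid motion in the phase plane $(x,s)$, where $s$ stands for the velocity. Functions of $(x,s)$ are evaluated at $s=u(t,x,y)$ unless otherwise stated. From \eqref{P} we get $|v|\le Ky$ and
\begin{equation}\label{vort}
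\cP u=g,\qquad \cP\om=0,\qquad \pa_y\om|_{y=0}=-g .
\end{equation}
For $\varphi=\varphi(t,x,s)$, the chain rule gives
\begin{equation}\label{chain}
\cP\,[\varphi(t,x,u)]=\pa_t\varphi+L\varphi-\om^2\,\pa_s^2\varphi .
\end{equation}
In particular $Lb=0$ and $\cP b=\om^2$.

\begin{lemma}\label{lem1}
One has $|u|\le|U|$. If $U(x)>0$ and $U'(x)\ge0$, then $u(t,x,y)\ge0$ for all $t$ and $y$.
\end{lemma}

\begin{proof}
The function $b$ is nonnegative on the wall and tends to $0$ at infinity. Its negative part tends to $0$ uniformly as $t\to0$, by (H1). Since $\cP(b+\eps t)>0$, the function $b+\eps t$ has no negative minimum. Hence $b\ge0$.

Now fix $x$ with $U(x)>0$ and $g(x)\ge0$. If $u(\cdot,x,\cdot)$ took a negative value, then $e^{-2Kt}u$ would have a negative minimum in $(t,y)$ at a point with $t>0$ and $y>0$. At that point $\pa_tu\le2Ku$. But the equation gives $\pa_tu\ge-u\pa_xu\ge Ku$, a contradiction.
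\end{proof}

Thus $u$ vanishes above the zeros of $U$. Using the symmetry $(x,u,U)\to(-x,-u,-U)$, we work from now on with $x\in I$, where either $I=\T$ and $U>0$, or $I$ is a closed interval with $U>0$ inside and $U=0$ at both ends. The symbol $\iint$ denotes integration over $I\times\R_+$.

\subsection{The shape of the profiles}

The next result is in the spirit of Sturm's theorem on the number of zeros, and of Nickel's results on steady layers \cite{Ni}. The difficulty is that different extrema of a profile travel at different speeds in $x$. However, the difference of their speeds is exactly the difference of their values.

\begin{proposition}\label{shape}
For all $t\in(0,T]$, $x\in I$ and $0\le y_1\le y_2\le y_3$,
$$u(t,x,y_2)\le\max\big(u(t,x,y_1),u(t,x,y_3)\big).$$
\end{proposition}

\begin{proof}
Write $u_i=u(t,x,y_i)$, and suppose that
$$G:=e^{-2Kt}\min(u_2-u_1,\;u_2-u_3)$$
has a positive supremum. Along a maximizing sequence, $t$ stays away from $0$ by (H1). Also $y_3$ stays bounded, because $u_3\le U(x)-c$ for some $c>0$. So the supremum is attained, with $x$ interior to $I$.

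We may replace $y_1$ by a minimum point of $u(t,x,\cdot)$ on $[0,y_2]$, and $y_3$ by a minimum point on $[y_2,\infty)$. By maximality of $G$, $y_2$ is then a maximum point on $[y_1,y_3]$, and $y_1<y_2<y_3$.

Freeze the $y_i$ and the number $u_2$, and let $\pa:=\pa_t+u_2\pa_x$. At $y_2$ the equation gives $\pa u_2\le g$. At an interior local minimum $y_i$ it gives
$$\pa u_i\ge g+(u_2-u_i)\,\pa_xu(t,x,y_i).$$
Therefore
\begin{equation}\label{diff}
\pa(u_2-u_i)\le K(u_2-u_i)
\end{equation}
for $i=3$, and for $i=1$ when $y_1>0$. If $y_1=0$ and $g(x)\le0$, then $u_1\equiv0$ and \eqref{diff} still holds for $i=1$. If $y_1=0$ and $g(x)>0$, then $u_3\ge0=u_1$ in a neighborhood of $(t,x)$ by Lemma \ref{lem1}, so that $G$ involves only $i=3$ there.

In all cases, \eqref{diff} shows that $G$ increases strictly when $(t,x)$ moves in the direction $-(1,u_2)$. This contradicts maximality.
\end{proof}

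Hence each profile is nonincreasing on some interval $[0,a(t,x)]$, possibly reduced to a point, and nondecreasing afterwards. We record two consequences. First,
\begin{equation}\label{sign}
\om(t,x,y)<0\quad\Longrightarrow\quad u(t,x,y)\le0\ \text{ and }\ g(x)<0 ,
\end{equation}
and a profile with $\om(t,x,0)>0$ is nondecreasing. Second, for every measurable $h\ge0$,
\begin{equation}\label{coarea}
\int_0^{U(x)}h(s)\,ds\ \le\ \int_0^\infty h(u)\,|\om|\,dy\ \le\ 2\int_{-U(x)}^{U(x)}h(s)\,ds .
\end{equation}

\subsection{Estimate of the vorticity}

Define $f_0$ on $[-1,1]$ by $f_0(\pm1)=0$ and
$$f_0\big(\erf(z/\sqrt2)\big)=\sqrt{2/\pi}\,e^{-z^2/2},\qquad z\in\R .$$
If $\eta=\erf(z/\sqrt2)$, then $d\eta=f_0\,dz$ and $f_0'=-z$. It follows that
\begin{equation}\label{f0}
f_0f_0''=-1,\qquad \int_0^1\frac{d\eta}{f_0(\eta)}=+\infty,\qquad f_0(\eta)\lesssim\sqrt{1-\eta^2}.
\end{equation}
The following bound has the form of Oleinik's estimates in Crocco variables \cite{OS}, but it holds in the presence of back flow. The use of $f_0$ in gradient bounds is borrowed from Bakry and Ledoux \cite{BL}.

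\begin{proposition}\label{grad}
For $t\in(0,T]$,
\begin{equation}\label{gradb}
|\om|\ \lesssim\ (1+t^{-1/2})\,U\,f_0(u/U)\ \lesssim\ (1+t^{-1/2})\sqrt b .
\end{equation}
\end{proposition}

\begin{proof}
Perturb $f_0$ slightly near $0$, to get a function $f$ on $(-1,1)$ with
$$0<f\le2f_0,\qquad ff''\le-\tfrac12,\qquad f'(0)<0 .$$
By concavity, $(1-\eta^2)|f'|\le2f$. Fix $t_0\in(0,T)$ and a large constant $\Lambda$. Set
$$\tau=t-t_0,\qquad k=\Lambda(1+\tau^{-1})^{1/2},\qquad \Om(t,x,s)=k\,Uf(\eta),\qquad \eta=s/U,$$
with $\Om=0$ where $U=0$. Since $L\eta=U'(1-\eta^2)$, we have
$$\pa_t\Om\ge-\frac{\Om}{2\tau},\qquad |L\Om|=kU|U'|\,\big|\eta f+(1-\eta^2)f'\big|\le3\|U'\|_\infty\Om,\qquad \Om\,\pa_s^2\Om\le-\frac{k^2}2 .$$

Let $Z=\om-\Om$. At a point where $Z>0$ we have $\om\neq0$, so that $|u|<U$ and $\Om$ is smooth. There $\om^2\ge\Om^2+2\Om Z$, and \eqref{chain} gives
$$\cP Z=-\pa_t\Om-L\Om+\om^2\pa_s^2\Om\le\Big(\frac1{2\tau}+3\|U'\|_\infty-\frac{k^2}2\Big)\Om-k^2Z\le-k^2Z$$
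if $\Lambda^2\ge1+6\|U'\|_\infty$. Hence $\cP(\tau Z)<0$ there. At a point of the wall where $Z>0$,
$$\pa_yZ=-g-kf'(0)\om\ \ge\ U\big(k^2f(0)|f'(0)|-\|U'\|_\infty\big)>0$$
for $\Lambda$ large. So $\tau Z$ has no positive maximum. On the other hand $\tau Z\le\tau|\om|$, which tends to $0$ uniformly as $\tau\to0$ or $y\to\infty$. We conclude that $\om\le\Om$.

For the lower bound, replace $f(\eta)$ by $f(-\eta)$ and take $Z=-\om-\Om$. The interior computation is the same. On the wall, $\pa_yZ=g+k|f'(0)|\,|\om|>0$ where $Z>0$. It remains to let $t_0\to0$.
\end{proof}

Combining \eqref{coarea} and \eqref{gradb}, we find
\begin{equation}\label{diss}
\sup|\om(t)|+\iint|\om(t)|+\iint\om(t)^2\ \lesssim\ 1,\qquad t\ge1 .
\end{equation}

\subsection{Integral estimates}

\begin{proposition}\label{growth}
For $1\le t\le T$, one has $\displaystyle\iint b(t)\lesssim\iint b(t)^\theta\lesssim t$.
\end{proposition}

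\begin{proof}
Let $\Phi=(b+\eps)^\theta-\eps^\theta$. By \eqref{chain} and \eqref{gradb}, $\cP\Phi$ vanishes where $b=0$, and elsewhere
$$\cP\Phi\lesssim U^2b^{\theta-2}\om^2\lesssim(1+t^{-1/2})\,U^2b^{\theta-3/2}|\om| .$$
As $\theta>\frac12$, \eqref{coarea} bounds the integral in $y$ of the right-hand side by $C(1+t^{-1/2})U^{2\theta}$. Moreover $\pa_y\Phi=0$ on the wall, and there is no flux through the ends of $I$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_R=\chi(ye^{Kt}/R)$. Since $|v|\le Ky$, we have $(\pa_t+v\pa_y)\chi_R\le0$. Hence
$$\frac d{dt}\iint\chi_R\Phi\le C(1+t^{-1/2})+\iint\Phi\,|\pa_y^2\chi_R| .$$
The last term tends to $0$ as $R\to\infty$, because $\Phi$ is bounded. We integrate from $t_0$ to $t$, let $R\to\infty$ and $\eps\to0$, and finally let $t_0\to0$ using (H2).
\end{proof}

We shall use functions that jump across vertical lines $\{x=x_j\}$ with $U'(x_j)=0$. By Lemma \ref{lem1}, the fluid crosses these lines from left to right only. A jump is called \emph{upward} if the limit from the right is at least the limit from the left, and \emph{downward} in the opposite case.

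\begin{lemma}\label{balance}
Let $\Phi(t,x,y)$, $1\le t\le T$, satisfy $0\le\Phi\le Cb$. Assume that $\Phi$ is $C^1$ in $t$, $C^2$ in $y$, and locally Lipschitz except for jumps across finitely many such lines. If all jumps are upward and the negative part of $\cP\Phi$ is integrable, then
$$\iint\Phi(t)-\iint\Phi(1)\ \ge\ \int_1^t\Big(\iint\cP\Phi-\int_I\pa_y\Phi|_{y=0}\Big).$$
If all jumps are downward and the positive part of $\cP\Phi$ is integrable, the reverse inequality holds.
\end{lemma}

\begin{proof}
Multiply $\cP\Phi$ by $\chi(y/R)$ and integrate by parts. A jump $[\Phi]$ contributes $\int u[\Phi]\chi\,dy$ to the time derivative of $\iint\chi\Phi$, and this term has the sign of the jump. The cut-off produces errors bounded by $CK\int_1^t\iint_{y\ge R}b$. They tend to $0$ as $R\to\infty$, by Proposition \ref{growth} and dominated convergence.
\end{proof}

The next estimate says that fluid cannot pile up in a region that the inviscid motion leaves in finite time.

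\begin{proposition}\label{transit}
Let $\varphi(x,s)$ have bounded derivatives $\pa_s\varphi$ and $\pa_s^2\varphi$ on $\{|s|\le U\}$. Assume that $\Phi=\varphi(x,u)$ is as in Lemma \ref{balance}, with upward jumps, and that $L\varphi\ge0$ along the solution for $t\ge1$. Then
$$\int_1^T\iint L\varphi\ \le\ C_\varphi\,T .$$
\end{proposition}

\begin{proof}
By \eqref{chain}, \eqref{diss} and Lemma \ref{balance}, the left-hand side is at most $\iint\Phi(T)+C_\varphi T$. We conclude with Proposition \ref{growth}.
\end{proof}

\section{Breakdown with a stagnation point}\label{sec4}

We prove Theorem \ref{th1}. By symmetry we may assume that $x_+$ is the right end of $I$, with $U'<0$ just to its left. Let $x_*<x_+$ be the point such that $U'(x_*)=0$ and $U'<0$ on $(x_*,x_+)$. We set
$$U_*=U(x_*)>0,\qquad \mathcal T=(x_*,x_+)\times\R_+ ,$$
and we assume $T\ge2$. The functions below are extended by zero outside $\mathcal T$, so that they have an upward jump at $x_*$.

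\subsubsection*{Lower bound on the trapped volume}

Let $\beta_\eps(b)=1-e^{-b/\eps}$. This function is increasing and concave, so that
$$\cP\beta_\eps(b)=(\beta_\eps'-u^2\beta_\eps'')\,\om^2\ge0,\qquad \pa_y\beta_\eps(b)|_{y=0}=0 .$$
We repeat the proof of Lemma \ref{balance}, this time keeping the contribution of the jump:
$$\iint_{\mathcal T}\beta_\eps(b(t))\ \ge\ \int_1^t\int_0^\infty u\,\beta_\eps(b)\big|_{x=x_*}\,dy\,dt' .$$
For $t'\ge1$, \eqref{gradb} gives $1\ge c\,|\om|/f_0(u/U_*)$ on the line $x=x_*$. With the first inequality in \eqref{coarea}, we obtain
\begin{equation}\label{low}
\iint_{\mathcal T}\beta_\eps(b(t))\ge Q(\eps)(t-1),\qquad
Q(\eps):=c\int_0^{U_*}\frac{s\,\beta_\eps\big(\frac12(U_*^2-s^2)\big)}{f_0(s/U_*)}\,ds .
\end{equation}
By \eqref{f0} and monotone convergence, $Q(\eps)\to+\infty$ as $\eps\to0$.

\subsubsection*{Upper bound on the trapped volume}

Take $\varphi=b\,\big(M-(1+x_+-x)s\big)$, with $M$ so large that $\varphi\ge0$ for $|s|\le U$. As $Lb=0$ and $g\le0$ on $[x_*,x_+]$,
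$$L\varphi=b\,\big(s^2+(1+x_+-x)|g|\big)\ge b\,(s^2+|g|).$$
Proposition \ref{transit} yields
\begin{equation}\label{vir}
\int_1^T\iint_{\mathcal T}b\,(u^2+|g|)\ \lesssim\ T .
\end{equation}

Let $b_0=U_*^2/4$ and $\delta=\eps^{1/(1-\theta)}$. We distinguish three ranges of $b$.
\begin{itemize}
\item If $b\ge b_0$, then $\beta_\eps(b)\le1\le b_0^{-\theta}b^\theta$.
\item If $b\le\delta$, then $\beta_\eps(b)\le b/\eps\le b^\theta$.
\item On the compact set $\{x_*\le x\le x_+,\ \delta\le b\le b_0\}$ of the phase plane, $s^2+|g|$ has a positive minimum. Indeed, for $x_*\le x\le x_+$ it vanishes only at $(x_*,0)$, where $b=2b_0$, and at $(x_+,0)$, where $b=0$.
\end{itemize}
Hence, on $\mathcal T$,
$$\beta_\eps(b)\le(1+b_0^{-\theta})\,b^\theta+C_\eps\,b\,(u^2+|g|).$$

\subsubsection*{Conclusion}

We integrate this inequality over $[1,T]\times\mathcal T$. By \eqref{low}, \eqref{vir} and Proposition \ref{growth},
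$$\tfrac12\,Q(\eps)\,(T-1)^2\ \le\ C_1T^2+C'_\eps\,T ,$$
where $C_1$ does not depend on $\eps$. Fix $\eps$ such that $Q(\eps)\ge16C_1$. Since $T\ge2$, the left-hand side is at least $2C_1T^2$, and so $T\le C'_\eps/C_1$. This proves Theorem \ref{th1}. Together with Lemma \ref{imp} in the appendix, it also proves Corollary \ref{cor}.

\section{Breakdown without a stagnation point}

We turn to Theorem \ref{th2}. If $U$ vanishes somewhere, then it has a rear stagnation point, because $U'$ has finitely many zeros, and Theorem \ref{th1} applies. We therefore assume that $U>0$ on $I=\T$, and that $u$ is a global regular solution satisfying (H1)--(H2). Constants may now depend on $u|_{t=1}$ as well.

The circle splits into finitely many favorable and adverse intervals. We denote by $(x_1,x_2)$ any of the adverse ones, so that $x_1$ is a strict local maximum of $U$ and $x_2$ a strict local minimum. Fluid could accumulate near the equilibria $(x_1,0)$ and $(x_2,0)$ of $L$, or on the orbits that go around the circle. We shall rule out a linear rate of accumulation in each case.

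\subsection{The layer near a pressure minimum}

\begin{lemma}\label{lens}
There is $\delta_1>0$ such that, for all $t\ge1$ and $x\in[x_1,x_1+\delta_1]$, the profile $u(t,x,\cdot)$ is nondecreasing, and $\om\ge\delta_1$ wherever $u\le\delta_1$.
\end{lemma}

\begin{proof}
\emph{Initial positivity.} On the line $x=x_1$, $u$ is a nonnegative solution of a linear parabolic equation in $(t,y)$, and it is positive for large $y$. The strong maximum principle and Hopf's lemma give $\om(1,x_1,0)>0$. By continuity and Proposition \ref{shape}, there is $c_0>0$ such that, at $t=1$ and for $|x-x_1|\le c_0$, the profiles are nondecreasing and $\om\ge c_0$ wherever $u\le c_0^2$.

\smallskip
\emph{The barrier.} Take $x_0<x_1<x_0'$ close to $x_1$, and set
$$\lambda(x,s)=U(x)^2-U(x_0)^2-s^2,\qquad \Sigma=\{x_0\le x\le x_0',\ s\ge0,\ \lambda\ge0\}.$$
We choose these points so that $\Sigma\subset\{|x-x_1|\le c_0,\ s\le c_0^2\}$, and so that $g$ vanishes on $[x_0,x_0']$ only at $x_1$. Note that $L\lambda=0$. Define
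$$\Om=\eps\lambda e^{\phi},\qquad \phi=Ms^2-\Lambda x+s(\eps^3-g),\qquad M=2/\lambda(x_1,0).$$
For $\Lambda$ large, independent of $\eps\le1$, we have on $\Sigma$
$$L\phi=s(2Mg-\Lambda-sg')-g^2+\eps^3g\ \le\ -s-g^2+C\eps^3 .$$
Moreover
$$\pa_s^2\Om=\eps e^\phi\big(-2-4s\,\pa_s\phi+\lambda(2M+(\pa_s\phi)^2)\big).$$
So there is a neighborhood $\mathcal N$ of $(x_1,0)$ in $\Sigma$, independent of $\eps$, on which $\Om\ge c\eps$ and $\pa_s^2\Om\ge c\eps$.

Consider a point where $(x,u)\in\Sigma$ and $0\le\om<\Om$. If $(x,u)\in\mathcal N$, assume also that $\om\ge\Om/2$. For $\eps$ small, $Z:=\Om-\om$ satisfies at this point
\begin{equation}\label{in}
\cP Z=\Om L\phi-\om^2\pa_s^2\Om<0 .
\end{equation}
Indeed, this expression is at most $C\eps^4-c\eps^3$ on $\mathcal N$, and at most $\Om(-c+C\eps^2)$ outside $\mathcal N$. If the point lies on the wall and $x\le x_1+\delta_1$, then
\begin{equation}\label{wall}
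\pa_yZ=\om\,\pa_s\Om+g=g\,(1-\Om\om)+\eps^3\Om\om>0 .
\end{equation}
For $x<x_1$, this holds because $g>0$. For $x_1\le x\le x_1+\delta_1$, the right-hand side is at least $c\eps^5-C\delta_1$, which is positive for $\delta_1$ small. We fix $\eps$ so that, in addition, $\Om\le c_0$ on $\Sigma$. Then we fix $\delta_1$, so small that also $[x_1,x_1+\delta_1]\times[0,\delta_1]\subset\mathcal N$ and $\Om\ge\delta_1$ on $\mathcal N$.

\smallskip
\emph{Comparison.} Let $t_1\in(1,\infty]$ be the first time at which $\om(t,x,0)$ vanishes for some $x\in[x_1,x_1+\delta_1]$. Up to time $t_1$, we have $u\ge0$ and $\om\ge0$ in the strip $x_0\le x\le x_1+\delta_1$. In this strip $Z\le0$ at $t=1$, at $x=x_0$, and for large $y$.

Suppose that $Z$ becomes positive before $t_1$. Take a small $z>0$, with $2z\le\inf_{\mathcal N}\Om$, and consider a point where $Z$ first reaches the value $z$. The conditions above hold at this point. By \eqref{wall} it is not on the wall. Hence $\pa_tZ\ge0$, $\pa_yZ=0$ and $\pa_y^2Z\le0$ there. Also $u\pa_xZ\ge0$, even if $x=x_1+\delta_1$. This contradicts \eqref{in}.

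Thus $\om\ge\Om$ up to time $t_1$. This forces $t_1=\infty$ and proves the lemma.
\end{proof}

We take the same $\delta_1$ for all adverse intervals. By Lemma \ref{lens} and \eqref{coarea}, $\iint\om^2\ge\delta_1^3$ for $t\ge1$. Lemma \ref{balance} with $\Phi=b$ then gives
\begin{equation}\label{Elow}
\iint b(t)\ \ge\ \delta_1^3\,(t-1).
\end{equation}

\subsection{The back flow near a pressure maximum}

On $[x_1,x_2]$, let $V=(U^2-U(x_2)^2)^{1/2}$, so that $VV'=g$. This function is Lipschitz. Indeed $g(x_2)=0$, and therefore
$$V(x)^2=2\int_x^{x_2}|g|\ \ge\ g(x)^2/\|g'\|_\infty .$$

\begin{lemma}\label{back}
There is $K_1>0$ such that $u\ge-V$ and $\om\ge-K_1V$, for $t\ge1$ and $x\in[x_1,x_2]$.
\end{lemma}

\begin{proof}
We have $\cP(u+V)=V'(u+V)$, with $V'<0$ on $(x_1,x_2)$. So $u+V$ has no negative interior minimum. By Lemma \ref{lem1} and (H1), it follows that $u+V\ge0$ for all $t>0$.

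For the second bound, we repeat the proof of the lower bound in Proposition \ref{grad}, with
$$Z=-\om-k\,V f\big(-\min(u,0)/V\big).$$
Near a point where $Z>0$ we have $\om<0$. By \eqref{sign} and the first bound, this implies $x_1<x<x_2$ and $-V<u\le0$. The computation at such a point uses only that $VV'=g$ and that $V'$ is bounded. Hence $Z\le0$.
\end{proof}

\subsection{Sublinear growth of the volume}

We write $|\cdot|$ for the measure of a subset of $\T\times\R_+$.

\begin{proposition}\label{vol}
For every $\delta>0$, one has $\displaystyle\int_1^T\big|\{b(t)\ge\delta\}\big|\,dt=o(T^2)$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Let $h$ be smooth and nondecreasing, with $h=0$ on $(-\infty,\frac14]$ and $h=1$ on $[\frac12,\infty)$. For a small $r>0$, set
$$H(x,s)=1\ \text{ on the favorable intervals},\qquad H(x,s)=h\Big(\frac{s+r}{V(x)}\Big)\ \text{ on the adverse ones}.$$
Let $\mu=8K_1r$. Along the solution, for $t\ge1$, $H$ has three properties.
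\begin{enumerate}
\item[(i)] $H=1$ where $V\le r/2$, because $u\ge-V$. In particular $H$ does not jump at $x_2$. Its jump at $x_1$ is downward.
\item[(ii)] $LH\le0$. Indeed, $z=(s+r)/V$ satisfies $Lz=V'(1-zs/V)$, and $zs/V\le\frac14$ when $\frac14\le z\le\frac12$.
\item[(iii)] $\om\ge-\mu/2$ on the support of $H$. Indeed, if $\om<0$ there, then $u\le0$ by \eqref{sign}. Hence $V\le4r$, and Lemma \ref{back} applies.
\end{enumerate}

\smallskip
\emph{The region $H<1$.} On an adverse interval, take
$$\varphi=\zeta(x)\,(V-s)_+^3,\qquad \zeta=1+\min(x-x_1,\delta_1),$$
and extend $\varphi$ by zero. Along the solution, $\varphi$ vanishes at $x_2$. Also $\varphi\lesssim b$, since $b\ge U(x_2)^2/2$ when $|u|\le V$. We compute
$$L\varphi=\big(\zeta's+3\zeta|V'|\big)(V-s)_+^3 .$$
By Lemma \ref{lens}, this is nonnegative along the solution, so Proposition \ref{transit} applies.

Where $H<1$, we have $V\ge r/2$ and $V-u\ge r/4$. The points with $x\le x_1+\delta_1$ and $u\le\delta_1$ lie in $\{y\le1\}$, by Lemma \ref{lens}. At all other points of $\{H<1\}$, we have $L\varphi\ge c_r>0$. Therefore
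\begin{equation}\label{v1}
\int_1^T\big|\{H<1\}\big|\,dt\le C_r\,T .
\end{equation}

\smallskip
\emph{The region $H=1$.} Set
$$A(x,s)=h(b/\delta)\,H,\qquad F(\om)=\frac{\mu}{\mu+\om},\qquad \Psi=A^2F(\om).$$
By (iii), on the support of $A$ we have
$$0<F\le2,\qquad |\om|F\le\mu,\qquad -4/\mu\le F'<0,\qquad 2(F')^2=FF'' .$$
From \eqref{vort} and \eqref{chain},
$$\cP\Psi=F\big(LA^2-\om^2\pa_s^2A^2\big)-A^2F''(\pa_y\om)^2-4A\,\pa_sA\;\om F'\pa_y\om .$$
The last term is at most $A^2F''(\pa_y\om)^2+2(\pa_sA)^2\om^2F$, and $LA^2\le0$ by (ii). Hence
$$\cP\Psi\ \lesssim\ \mu\,\big((\pa_sA)^2+|\pa_s^2A|\big)\,|\om| .$$
The derivatives of $H$ occur only where $V\ge r/2$, and there $\int\big((\pa_sH)^2+|\pa_s^2H|\big)ds\lesssim1/V$. By \eqref{coarea}, we get
$$\iint(\cP\Psi)_+\le C_\delta\,\rho(r),\qquad \rho(r):=r+\sum\int_{x_1}^{x_2}\min\Big(1,\frac rV\Big)dx ,$$
where the sum runs over the adverse intervals. By dominated convergence, $\rho(r)\to0$ as $r\to0$.

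On the wall,
$$-\pa_y\Psi=-\pa_s(A^2)\,\om F+A^2F'g .$$
Since $\pa_sb=0$ at $s=0$, the first term is supported in $\{2r\le V\le4r\}$, where it is bounded by $C\mu/r\lesssim1$. The second term is nonpositive on the favorable intervals. On an adverse interval it is supported in $\{V\le4r\}$, and its integral is at most
$$\frac4\mu\int_{\{V\le4r\}}V|V'|\,dx\ \lesssim\ r .$$
So the wall contributes at most $C\rho(r)$.

By (i), the jumps of $\Psi$ are downward, and Lemma \ref{balance} gives
$$\iint\Psi(t)\le C_\delta\big(1+\rho(r)\,t\big).$$
Now $\Psi\ge\frac12$ on $\{b\ge\delta,\ H=1,\ \om\le\mu\}$, while $|\{\om>\mu\}|\lesssim1/\mu$ by \eqref{diss}. Combining this with \eqref{v1}, we obtain
$$\int_1^T\big|\{b\ge\delta\}\big|\,dt\le C_\delta\,\rho(r)\,T^2+C_{\delta,r}\,T .$$
We divide by $T^2$, let $T\to\infty$, and then let $r\to0$.
\end{proof}

\subsubsection*{Conclusion}

For any $\delta>0$, we have $b\le\delta^{1-\theta}b^\theta+C\,\mathbf 1_{\{b\ge\delta\}}$. Propositions \ref{growth} and \ref{vol} give
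$$\limsup_{T\to\infty}\frac1{T^2}\int_1^T\iint b\ \lesssim\ \delta^{1-\theta}.$$
For $\delta$ small this contradicts \eqref{Elow}. Theorem \ref{th2} is proved.

\section{Conclusions}\label{conc}

Under a generic steady outer flow on a closed wall, a Prandtl layer that starts from a monotonic state cannot stay regular forever. We end with some comments on the scope of this result.

\begin{itemize}
\item As in \cite{EE,KVW}, the argument is by contradiction. It does not locate the first singularity, and it does not give its rate or the self-similar structure predicted in \cite{VS} and obtained in \cite{CGM} without viscosity. The bound $T_*$ is effective, but we make no attempt to approach the numerical value.

\item The two structural steps, Lemma \ref{lem1} and Proposition \ref{shape}, use only a lower bound on $\pa_xu$ at local minima of the profiles. This agrees with the numerical picture, in which $\pa_xu\to-\infty$ on the curve of zero vorticity. To turn it into a blow-up criterion one would need a continuation principle, which we do not prove.

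\item It is natural to expect breakdown for every non-constant $U$. Among analytic outer flows, the only ones not covered here are those that have no zero and have a horizontal inflection point.

\item By Corollary \ref{cor}, the flow past an impulsively started body cannot be described beyond time $T_*$ by the potential flow and a regular Prandtl layer. What the Navier--Stokes solutions do after that time, as the viscosity vanishes, is not addressed here.
\end{itemize}

\appendix

\section{The impulsive start}

\begin{lemma}\label{imp}
An impulsively started solution satisfies {\rm(H1)} with $m=\erf(y/2\sqrt t)$, and {\rm(H2)} with $\theta=\frac34$ and $Y_0=0$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on the solution. Let $w=u-Um$. For fixed $x$,
$$\pa_tw+v\pa_yw-\pa_y^2w=g-u\pa_xu-Uv\,\pa_ym .$$
The right-hand side is bounded, because $|v|\le Ky$ and $y\pa_ym$ is bounded. The function $w$ is bounded, and vanishes on the wall and at infinity.

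Let $\delta>0$. For $t_0$ small enough, $|w(t_0)|\le\delta$ on $\{y\ge\delta\}$. Set
$$\tau=t-t_0+\delta^2,\qquad B=(\delta^2/\tau)^{1/4}e^{-y^2/(8\tau)} .$$
Then $B\ge e^{-1/8}$ for $t=t_0$ and $y\le\delta$. Moreover
$$(\pa_t+v\pa_y-\pa_y^2)B\ge\Big(\frac1{16\tau^2}-\frac K{4\tau}\Big)y^2B\ge0\qquad\text{for }\tau\le\frac1{4K}.$$
The maximum principle gives $|w|\le\delta+Ct+CB$ for these times. We let $t_0\to0$ and then $\delta\to0$. This yields $|w|\le Ct$ for small $t$, hence (H1).

Next, $q=U-u$ satisfies $\cP q=-U'q$, while $\cP\exp(t-ye^{-Kt})\ge0$. We compare these functions from time $t_0$ and let $t_0\to0$, using that $q(t_0)\to0$ uniformly on $\{y\ge1\}$. We find
$$|q|\le C\,e^{\|U'\|_\infty t}\exp(t-ye^{-Kt}).$$
By dominated convergence, $\iint|q(t)|^{3/4}\to0$ as $t\to0$.
\end{proof}

\end{document}
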